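\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\sP}{\mathcal P}
\newcommand{\sF}{\mathcal F}
\newcommand{\sH}{\mathcal H}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\csupp}{csupp}
\DeclareMathOperator{\ri}{ri}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gr}{gr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Decomposing weak $L^1$ transport in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study weak optimal transport (WOT) with barycentric costs. Bayraktar and Norgilas showed that, on the line and for the $L^1$ cost, the marginals split into three pairs, which the optimizers couple by a submartingale, a martingale and a supermartingale. We prove such a decomposition in every dimension and for every convex cost, assuming for $d\geq2$ that the target is absolutely continuous. The main step shows that the irreducible convex paving has no Nikodym sets.

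We then apply this to a constrained transport problem, and prove the extreme point conjecture of Ghoussoub, Kim and Lim in all dimensions.

Finally we show that the assumption on the target cannot be dropped.
\end{abstract}
\maketitle

\section{Introduction}
Let $\mu,\nu$ be probability measures on $\R^d$ with finite first moments, and let $h:\R^d\to\R$ be convex. The WOT problem with barycentric cost is to determine
\begin{equation}\label{eq:wot}
V_h(\mu,\nu):=\min_{\pi\in\Pi(\mu,\nu)}\int h(x-\overline{\pi_x})\,\mu(dx)
\end{equation}
and the set $\Pi^*(\mu,\nu)$ of minimizers. Here $\Pi(\mu,\nu)$ is the set of couplings $\pi(dx,dy)=\mu(dx)\pi_x(dy)$, and $\overline\eta$ is the mean of $\eta$. If $h$ is a norm and $\mu\leq_c\nu$ (convex order), then $\Pi^*(\mu,\nu)$ is the set $\Pi_M(\mu,\nu)$ of martingale couplings.

The problem goes back to Gozlan et al.\ \cite{GRST}. It is well understood for strictly convex $h$: see \cite{GRSST,BBP} for the line, \cite{GJ} for the quadratic cost, and Beiglb\"ock et al.\ \cite{BPRS}, who also prove dual attainment and complementary slackness for general costs. For $d=1$ and $h=|\cdot|$, Bayraktar and Norgilas \cite[Theorem 3.1]{BN} split $(\mu,\nu)$ into three pairs. The optimizers are the sums of a submartingale, a martingale and a supermartingale coupling of these pairs, and $V_h$ is the sum of the absolute differences of their means. This complements the irreducible decompositions of \cite{BJ,BNT,NS}.

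For $d\geq2$ the splitting of $\nu$ is a difficulty already in the martingale case. De March and Touzi \cite{DT} (see also Ob\l\'oj and Siorpaes \cite{OS}) constructed disjoint, relatively open convex cells whose closures no martingale coupling can leave. But mass can be sent to the boundaries of the cells, and the part of $\nu$ that belongs to a cell may then depend on the coupling \cite[Remark 2.3]{DT}. Absolute continuity is not an obvious remedy, since the endpoints of disjoint segments in $\R^3$ can fill a set of positive volume. Such Nikodym sets (see \cite{AKP}) are an obstruction in Ghoussoub et al.\ \cite{GKL}. Similarly, the duality theory of De March \cite{DM1} covers absolutely continuous targets for $d\leq3$, and uses a further assumption, such as the continuum hypothesis, beyond that.

\subsection{Our contribution} We work in any dimension, with any convex $h$ such that
\begin{equation}\label{eq:growth}
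h(x-y)\leq a(x)+b(y)\quad\text{for some }a\in L^1(\mu),\ b\in L^1(\nu).
\end{equation}
This is automatic for norms, and holds for $|\cdot|^p$ when the $p$-th moments are finite.

\textit{Section \ref{sec:wot}: Decomposition of the optimizers.} Our main result is Theorem \ref{thm:main}. If $d=1$, or if $\nu\ll\Leb$, there are canonical disintegrations $\mu=\int\mu_i\,\m(di)$ and $\nu=\int\nu_i\,\m(di)$ into irreducible pairs such that
\[
V_h(\mu,\nu)=\int h(\overline{\mu_i}-\overline{\nu_i})\,\m(di).
\]
A coupling is optimal if and only if it couples each $\mu_i$ with $\nu_i$ and keeps $x-\overline{\pi_x}$ in the face of $h$ at $\overline{\mu_i}-\overline{\nu_i}$. For the Euclidean norm this last condition reads
\begin{equation}\label{eq:euclid}
\overline{\pi_x}-x\in\R_+(\overline{\nu_i}-\overline{\mu_i}).
\end{equation}
So each piece is a martingale, or else a submartingale in one fixed direction and a martingale in the orthogonal ones. For $d=1$ this gives the decomposition of \cite{BN}. When $\nu\ll\Leb$ we also find all sets that no optimizer charges.

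We first describe $\Pi^*(\mu,\nu)$ by cells and faces for arbitrary marginals (Theorem \ref{thm:cells}). This step builds on \cite{BPRS} and on the martingale theory. In the martingale case its part (ii) is due to \cite{DT}, and its part (iii), conjectured in \cite{OS}, to Ciosmak \cite{Ci}. The main new step is Theorem \ref{thm:nikodym}: the boundary points that an optimizer uses form a Lebesgue null set, and absolute continuity passes to the cells. For the faces of one convex function, results of this kind are due to Larman \cite{La} and Caravenna and Daneri \cite{CD}. We borrow the idea of approximating by finitely many cones from \cite{CD}, and that of moving a set along the cells from Bianchini and Cavalletti \cite{BC}. Here, however, the cells are cut out only in the limit by a sequence of convex functions, which need not converge.

\textit{Section \ref{sec:cot}: Constrained optimal transport.} We optimize $\int|x-y|\,d\pi$ over $\Pi_M(\mu,\nu)$ with $\mu\ll\Leb$, and show that $\supp\pi_x$ consists of extreme points of its convex hull (Theorem \ref{thm:GKL}). This is Conjecture 1 of \cite{GKL}. It was proved there under dual attainment, and for $d=2$ with compactly supported $\nu$, among other cases.

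\textit{Section \ref{sec:singular}: Singular targets.} The splitting of $\nu$ can fail for every $d\geq2$. For $d\geq3$ it can fail even if $\nu$ vanishes on all sets of dimension less than $d$. For $d\geq4$ we show that no single set, however its boundary points are chosen, describes the null sets of the martingale couplings (Proposition \ref{prop:nocarrier}). We do not settle this last question for singular targets in dimensions $2$ and $3$.

\section{Measures, faces and duality}
Let $\sP$ be the set of probability measures on $\R^d$ with finite first moment. We write $\ri$ for the relative interior, $\sH^k$ for Hausdorff measure, and $\csupp\eta$ for the closed convex hull of $\supp\eta$. For $\eta\in\sP$ we have $\overline\eta\in\ri\csupp\eta$, and
\begin{equation}\label{eq:core}
\text{each }y\in\ri\csupp\eta\text{ is the mean of some }\rho\in\sP\text{ with }\rho\leq L\eta\text{ for some }L\in\mathbb N.
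\end{equation}
Indeed, the means of such $\rho$ form a convex set whose closure is $\csupp\eta$.

The non-empty closed convex sets form a Polish space under the topology generated by the maps $K\mapsto\dist(y,K)$. For a Borel kernel, the map $x\mapsto\csupp\pi_x$, its dimension, and the graph of its relative interior are Borel. Measurable selections are taken by the Jankov--von Neumann theorem \cite[Theorem 18.1]{Kec}.

A Borel set is \textit{$\Pi$-polar} (resp.\ \textit{$\Pi^*$-polar}) if it is null for every element of $\Pi(\mu,\nu)$ (resp.\ $\Pi^*(\mu,\nu)$). The set $\Pi(\mu,\nu)$ is weakly compact. Since the marginals are fixed, the Scorza-Dragoni theorem shows that $\pi\mapsto\int u\,d\pi$ is continuous on it whenever $u$ is Borel in $x$, continuous in $y$, and $|u(x,y)|\leq f(x)+C|y|$ with $f\in L^1(\mu)$.

The \textit{face of $h$ at $z$}, denoted $\sF_h(z)$, is the projection to $\R^d$ of the smallest face of the epigraph of $h$ that contains $(z,h(z))$. It is closed and convex, and $z'\in\sF_h(z)$ implies $\sF_h(z')\subseteq\sF_h(z)$. An affine minorant that touches $h$ at $z$ equals $h$ on $\sF_h(z)$. For an integrable random vector $Z$,
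\begin{equation}\label{eq:jensen}
\E h(Z)=h(\E Z)\iff Z\in\sF_h(\E Z)\text{ a.s.}
\end{equation}
For the forward implication apply \cite[Theorem 18.1]{Ro} to the closed convex support of $(Z,h(Z))$. For the Euclidean norm $\sF_h(z)=\R_+z$, and for strictly convex $h$ we have $\sF_h(z)=\{z\}$.

We will use the following form of duality twice.

\begin{lemma}\label{lem:dual}
Let $T\in L^1(\mu;\R^d)$ be such that $\Pi_T:=\{\pi\in\Pi(\mu,\nu):\overline{\pi_x}=T(x)\ \mu\text{-a.e.}\}$ is non-empty. Let $c$ be Borel in $x$ and $1$-Lipschitz in $y$, with $|c(x,y)|\leq|y-T(x)|$, and put $s:=\max_{\Pi_T}\int c\,d\pi$. For every $\varepsilon>0$ there are a Lipschitz function $g$ and affine functions $\ell_x$, Borel in $x$, such that
\[
g-\ell_x\geq c(x,\cdot)\ \text{ on }\R^d\text{ for $\mu$-a.e. }x,\qquad \int\big(g(y)-\ell_x(y)\big)\,d\pi\leq s+\varepsilon\ \text{ for all }\pi\in\Pi_T.
\]
If $c$ is convex in $y$, then $g$ can be taken convex.
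\end{lemma}
\begin{proof}
For a Borel $p:\R^d\to\R^d$ set $u_p(x,y):=c(x,y)+p(x)\cdot(y-T(x))$. Then
\[
\inf_{|p|\leq M}\int u_p\,d\pi=\int c\,d\pi-M\int|\overline{\pi_x}-T(x)|\,\mu(dx).
\]
These functions of $\pi$ are upper semicontinuous on the compact set $\Pi(\mu,\nu)$ and decrease in $M$. Hence their maxima tend to $s$. By the minimax theorem there is a bounded $p$ with $\max_{\Pi(\mu,\nu)}\int u_p\,d\pi\leq s+\varepsilon/2$.

Kantorovich duality holds for Borel costs that are bounded in modulus by a sum of integrable functions of $x$ and of $y$ \cite[Section 2]{Kel}. It gives $f\in L^1(\mu)$ and $g_0\in L^1(\nu)$ with $u_p(x,y)\leq f(x)+g_0(y)$ and $\int f\,d\mu+\int g_0\,d\nu\leq s+\varepsilon$. Take
\[
g(y):=\sup_{x:f(x)<\infty}\{u_p(x,y)-f(x)\}\leq g_0(y),\qquad \ell_x(y):=p(x)\cdot(y-T(x))-f(x).\qedhere
\]
\end{proof}

\section{Weak optimal transport in $\R^d$}\label{sec:wot}
Fix $\mu,\nu\in\sP$ and a convex $h$ satisfying \eqref{eq:growth}. Subtracting an affine function from $h$ changes neither its faces nor the optimizers, so we assume $h\geq0$. Write $z_\pi(x):=x-\overline{\pi_x}$.

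\subsection{Cells and faces}
Call $\hat\pi\in\Pi^*(\mu,\nu)$ \textit{maximal} if, with
\[
K(x):=\csupp\hat\pi_x,\qquad F(x):=\sF_h(z_{\hat\pi}(x)),
\]
every $\pi\in\Pi^*(\mu,\nu)$ satisfies
\begin{equation}\label{eq:char}
\supp\pi_x\subseteq K(x)\quad\text{and}\quad z_\pi(x)\in F(x)\qquad\text{for $\mu$-a.e. }x.
\end{equation}

\begin{lemma}\label{lem:max}
A maximal optimizer $\hat\pi$ exists. Up to $\mu$-null sets, $K$ and $F$ do not depend on its choice. If $\pi$ is optimal, then $(\pi+\hat\pi)/2$ is maximal.
\end{lemma}
\begin{proof}
If $\pi^n\to\pi$ in $\Pi(\mu,\nu)$, then $z_{\pi^n}\to z_\pi$ weakly in $L^1(\mu)$. By Mazur's lemma, convex combinations of the tails of this sequence converge a.e. By Fatou's lemma the cost is lower semicontinuous, so $\Pi^*(\mu,\nu)$ is non-empty, convex and compact.

Let $(\pi^n)_{n\geq1}$ be dense in it and put $\hat\pi:=\sum2^{-n}\pi^n$. All these couplings have the same cost, so $h(z_{\hat\pi})=\sum2^{-n}h(z_{\pi^n})$ a.e. By \eqref{eq:jensen}, each $\pi^n$ satisfies \eqref{eq:char}. The first condition in \eqref{eq:char} passes to limits because $\pi\mapsto\int\dist(y,K(x))\,d\pi$ is continuous. The second does so by Mazur's lemma. Thus $\hat\pi$ is maximal. The other two claims follow from the definition and \eqref{eq:jensen}.
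\end{proof}

Fix a maximal $\hat\pi$. The sets $J(x):=\ri K(x)$ are the \textit{cells}, and $\gr J:=\{(x,y):y\in J(x)\}$. As in \cite{DT,OS}, we detect the cells with sequences of convex functions.

\begin{lemma}\label{lem:theta}
There are a Borel set $X^*$ with $\mu(X^*)=1$, finite convex functions $g_n$, and affine functions $\ell_{n,x}$, Borel in $x$, with the following properties. Put
\[
\theta_n(x,y):=g_n(y)-\ell_{n,x}(y),\qquad Z(x):=\{y:\theta_n(x,y)\to0\}.
\]
For all $x,x'\in X^*$:
\begin{enumerate}
\item[(a)] $\theta_n(x,\cdot)\geq\dist(\cdot,K(x))$ on $\R^d$;
\item[(b)] $\hat\pi_x(Z(x))=1$ and $J(x)\subseteq Z(x)\subseteq K(x)$;
\item[(c)] if $J(x)\cap Z(x')\neq\emptyset$, then $J(x)\subseteq Z(x')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:dual} with $T(x)=\overline{\hat\pi_x}$, $c(x,y)=\dist(y,K(x))$ and $\varepsilon=2^{-n}$. Every element of $\Pi_T$ is optimal, so $s=0$ by \eqref{eq:char}. This gives (a) and $\sum_n\int\theta_n\,d\hat\pi<\infty$. Hence $\hat\pi_x(Z(x))=1$ for all $x$ in a Borel set of full measure. The set $Z(x)$ is convex and, by (a), lies in $K(x)$. Its closure is therefore $K(x)$, which proves (b).

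For (c), let $y\in J(x)\cap Z(x')$ and $z\in J(x)$. Write $y=\lambda z+(1-\lambda)z'$ with $z'\in J(x)$ and $\lambda\in(0,1)$. Since $\theta_n(x',\cdot)-\theta_n(x,\cdot)$ is affine,
\[
\lambda\theta_n(x',z)+(1-\lambda)\theta_n(x',z')=\lambda\theta_n(x,z)+(1-\lambda)\theta_n(x,z')+\theta_n(x',y)-\theta_n(x,y)\to0.
\]
Both terms on the left are non-negative, so $z\in Z(x')$.
\end{proof}

We also need an exact dual optimizer. The cost $(x,\rho)\mapsto h(x-\overline\rho)$ is convex and $W_1$-continuous in $\rho$. It satisfies condition (B) of \cite{BPRS} by \eqref{eq:growth} and Jensen's inequality, and condition (C) by the continuity of $h$. So \cite[Theorem 1.2]{BPRS} gives Borel functions $f\in L^1(\mu)$ and $\psi\in L^1(\nu)$, the latter possibly taking the value $+\infty$, such that
\begin{equation}\label{eq:BPRS}
f(x)-\int\psi\,d\rho\leq h(x-\overline\rho)\quad\text{for all $x$ and all $\rho\in\sP$ with }\psi\in L^1(\rho).
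\end{equation}
Moreover, equality holds at $\rho=\hat\pi_x$ for $\mu$-a.e.\ $x$.

\begin{lemma}\label{lem:Phi}
There are a lower semicontinuous convex $\Phi$ with $\Phi=\psi$ $\nu$-a.e., and affine functions $\ell_x\leq\Phi$, such that for $\mu$-a.e.\ $x$
\[
\Phi=\ell_x\text{ on }K(x),\qquad h(z)\geq f(x)-\ell_x(x-z)\text{ for all $z$, with equality on }F(x).
\]
\end{lemma}
\begin{proof}
The function $\varphi(m):=\inf\{\int\psi\,d\rho:\overline\rho=m,\ \psi\in L^1(\rho)\}$ is convex, and $\varphi\leq\psi$. Let $x$ be a point at which \eqref{eq:BPRS} holds with equality for $\hat\pi_x$. Then $\varphi$ dominates the finite concave function $f(x)-h(x-\cdot)$, and both equal $\int\psi\,d\hat\pi_x$ at $\overline{\hat\pi_x}$. Choose an affine $\ell_x$ between them. This gives the statement about $h$, and $\ell_x=\psi$ $\hat\pi_x$-a.e.

Let $\Phi\leq\psi$ be the supremum of these $\ell_x$. Then $\ell_x=\Phi=\psi$ $\hat\pi_x$-a.e. So $\Phi=\psi$ $\nu$-a.e., and the closed convex set $\{\Phi\leq\ell_x\}$ contains $K(x)$.
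\end{proof}

\begin{theorem}\label{thm:cells}
Let $\mu,\nu\in\sP$ and let $h$ be convex and satisfy \eqref{eq:growth}.
\begin{enumerate}
\item[(i)] A coupling $\pi\in\Pi(\mu,\nu)$ is optimal if and only if it satisfies \eqref{eq:char}.
\item[(ii)] Any two cells $J(x),J(x')$ with $x,x'\in X^*$ are equal or disjoint.
\item[(iii)] A Borel subset of $\gr J$ is $\Pi^*$-polar if and only if it is $\Pi$-polar.
\end{enumerate}
\end{theorem}
\begin{proof}
(i) If \eqref{eq:char} holds, Lemma \ref{lem:Phi} gives $h(z_\pi(x))=f(x)-\ell_x(\overline{\pi_x})=f(x)-\int\Phi\,d\pi_x$. So the cost of $\pi$ is $\int f\,d\mu-\int\psi\,d\nu$, which is also the cost of $\hat\pi$. The converse is the maximality of $\hat\pi$.

(ii) If two cells meet, each lies in the closure of the other by Lemma \ref{lem:theta}.

(iii) Let $N\subseteq\gr J$ and $\gamma\in\Pi(\mu,\nu)$ satisfy $\gamma(N)>0$. By \eqref{eq:core}, after shrinking $N$, there are $L\in\mathbb N$ and a measurable family of probability measures $\rho_{x,y}\leq L\hat\pi_x$ with mean $y$, for $(x,y)\in N$. Write $\hat\pi(dx',dy)=\hat\pi^y(dx')\nu(dy)$ and set
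\[
\kappa:=\int_N\int(\delta_x-\delta_{x'})\otimes(\delta_y-\rho_{x,y})\,\hat\pi^y(dx')\,\gamma(dx,dy).
\]
The terms $\delta_x\otimes\rho_{x,y}$ integrate to at most $L\hat\pi$, and the terms $\delta_{x'}\otimes\delta_y$ to at most $\hat\pi$. Hence $\pi:=\hat\pi+\kappa/(L+1)\geq\gamma|_N/(L+1)$. Adding $\kappa$ changes neither the marginals nor the conditional means. So $\pi$ is optimal and charges $N$. The other implication is trivial.
\end{proof}

\subsection{Cells and Lebesgue measure}
Let $X_k:=\{x\in X^*:\dim J(x)=k\}$. The next lemma is the core of the paper.

\begin{lemma}\label{lem:volume}
Let $1\leq k\leq d$ and let $A\subseteq\bigcup_{x\in X_k}Z(x)$ be Lebesgue measurable. If $\sH^k(A\cap J(x))=0$ for every $x\in X_k$, then $\Leb(A)=0$.
\end{lemma}
\begin{proof}
Suppose not. We may assume that $A$ is compact with $\Leb(A)>0$.

\textit{Step 1: uniform estimates.} For each $y\in A$ we can find a coordinate projection $R:\R^d\to\R^k$, affinely independent $v_0,\dots,v_k\in\mathbb Q^k$, an integer $M$, and points $x,z_0,\dots,z_k$ such that
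\[
x\in X_k,\qquad y,z_0,\dots,z_k\in Z(x),\qquad Rz_j=v_j,\qquad |z_j|\leq M.
\]
There are countably many choices of $(R,(v_j),M)$, and for each of them these conditions are Borel. So one choice works on a subset of $A$ of positive measure, with measurable selections $x(y)$ and $z_j(y)$. Write $K_y:=K(x(y))$ and $\theta_n^y:=\theta_n(x(y),\cdot)$.

Apply Lusin's theorem to the maps $y\mapsto\dist(q,K_y)$, $q\in\mathbb Q^d$, and then Egorov's theorem. After replacing $A$ by a compact subset of positive measure, $(y,z)\mapsto\dist(z,K_y)$ is continuous on $A\times\R^d$, and there are $\varepsilon_n\to0$ such that for all large $n$
\[
\theta^y_n(y)<\varepsilon_n\quad\text{and}\quad\theta_n^y(z_j(y))<\varepsilon_n\qquad\text{for all }y\in A\text{ and all }j.
\]
Let $\Delta$ be the open simplex with vertices $v_j$. The points $z_j(y)$ are affinely independent, so $R$ is injective on $\aff K_y$. For $v\in\Delta$, the unique $z\in K_y$ with $Rz=v$ lies in $J(x(y))$. By convexity it satisfies $|z|\leq M$ and $\theta_n^y(z)<\varepsilon_n$.

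\textit{Step 2: a volume inequality.} For $v\in\Delta$ define
\[
W_v:=\Big\{\frac{y+z}2:\ y\in A,\ Rz=v,\text{ and }y,z\in K_{y'}\text{ for some }y'\in A\Big\}.
\]
Each $W_v$ is compact, and $\{(v,w):w\in W_v\}$ is closed in $\Delta\times\R^d$. We claim that
\begin{equation}\label{eq:BM}
\Leb(W_v)\geq2^{-d}\Leb(A).
\end{equation}

Fix a large $n$. By compactness there are $y_1,\dots,y_m\in A$ such that the functions $\vartheta_i:=\theta_n^{y_i}$ satisfy $\min_i\vartheta_i<\varepsilon_n$ on $A$. The differences $\vartheta_j-\vartheta_i$ are affine. If one of them is constant we discard the larger function, so we may assume that none is constant. Then the sets
\[
C_i:=\{y\in A:\vartheta_i(y)<\vartheta_j(y)\text{ for all }j\neq i\}
\]
partition $A$ up to a null set. Let $\zeta_i$ minimize $\vartheta_i$ over the compact set $\{z:Rz=v,\ |z|\leq M\}$. We have $\vartheta_i<\varepsilon_n$ on $C_i\cup\{\zeta_i\}$. By Lemma \ref{lem:theta}(a), this set lies within distance $\varepsilon_n$ of $K_{y_i}$.

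Let $i\neq j$ and $\Lambda:=\vartheta_j-\vartheta_i$. Adding $\vartheta_i(\zeta_i)\leq\vartheta_i(\zeta_j)$ and $\vartheta_j(\zeta_j)\leq\vartheta_j(\zeta_i)$ gives $\Lambda(\zeta_i)\geq\Lambda(\zeta_j)$. Also $\Lambda>0$ on $C_i$ and $\Lambda<0$ on $C_j$. Since $\Lambda$ is affine, the sets $(C_i+\zeta_i)/2$ and $(C_j+\zeta_j)/2$ are disjoint. Hence $E_n:=\bigcup_i(C_i+\zeta_i)/2$ has measure $2^{-d}\Leb(A)$.

The sets $E_n$ are uniformly bounded. By the compactness of $A$ and the continuity from Step 1, every cluster point of a sequence $w_n\in E_n$ lies in $W_v$. So every open neighbourhood of $W_v$ contains $E_n$ for large $n$, and \eqref{eq:BM} follows.

\textit{Step 3: integration over $v$.} Fix $w\in\R^d$ and suppose that $w=(y+z)/2\in W_v$, with $y'$ as in the definition of $W_v$. Since $y\in K_{y'}$ and $z\in J(x(y'))$, we have $w\in J(x(y'))$. Distinct cells are disjoint, so $K:=K_{y'}$ is determined by $w$ alone, and
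\[
v=2Rw-Ry\in2Rw-R(A\cap K).
\]
The relative boundary of $K$ is $\sH^k$-null, so $\sH^k(A\cap K)=0$. Thus $\{v\in\Delta:w\in W_v\}$ is null in $\R^k$ for every $w$. By Fubini's theorem $\int_\Delta\Leb(W_v)\,dv=0$, which contradicts \eqref{eq:BM}.
\end{proof}

Let $U:=\bigcup_{x\in X^*}J(x)$, and for $y\in U$ let $j(y)$ be the cell that contains $y$ (we identify a cell with its closure when it is used as a label). The graph of $j$ is analytic, so $j$ is universally measurable.

\begin{theorem}\label{thm:nikodym}
Let $\mu,\nu\in\sP$ and let $h$ be convex and satisfy \eqref{eq:growth}.
\begin{enumerate}
\item[(i)] For each $\pi\in\Pi^*(\mu,\nu)$ there is a Lebesgue null set $B$ such that $y\in J(x)\cup B$ for $\pi$-a.e.\ $(x,y)$. In particular, $\pi(\gr J)=1$ if $\nu\ll\Leb$.
\item[(ii)] Let $\rho\ll\Leb$ be a probability measure concentrated on $U$, and let $(\rho_J)$ be its disintegration along $j$. Then $\rho_J\ll\sH^{\dim J}|_J$ for $j_\#\rho$-a.e.\ $J$.
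\end{enumerate}
\end{theorem}
\begin{proof}
(i) By Lemma \ref{lem:max} we may take $(\pi+\hat\pi)/2$ as the maximal optimizer, so it suffices to treat $\hat\pi$. For $k\geq1$ consider the analytic set $B_k:=\bigcup_{x\in X_k}(Z(x)\setminus J(x))$. Suppose that $y\in Z(x)\setminus J(x)$ lies in $J(x')$, with $x,x'\in X_k$. Then $J(x')\subseteq K(x)$ by Lemma \ref{lem:theta}(c). The dimensions agree, so $J(x')\subseteq J(x)$, a contradiction. Thus $B_k$ meets no cell of dimension $k$, and it is null by Lemma \ref{lem:volume}. Since $Z(x)=J(x)$ on $X_0$, Lemma \ref{lem:theta}(b) shows that $B:=\bigcup_{k\geq1}B_k$ works.

(ii) Let $A_k$ be the set of $y\in U$ with $\dim j(y)=k\geq1$ and
\[
\limsup_{r\downarrow0}\,r^{-k}\rho_{j(y)}(\{z:|z-y|<r\})=\infty.
\]
By the differentiation theorem for measures, $A_k$ meets each $k$-dimensional cell $J$ in an $\sH^k$-null set, and for a.e.\ such $J$ it carries the singular part of $\rho_J$. Lemma \ref{lem:volume} gives $\rho(A_k)=0$, so $\rho_J(A_k)=0$ for a.e.\ $J$. For $k=0$ there is nothing to prove.
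\end{proof}

\subsection{The decomposition}
We group the starting points by their cells, except that points whose cell is a singleton are kept apart. Formally, let $i(x):=(K(x),0)$ if $\dim K(x)\geq1$, and $i(x):=(K(x),x)$ otherwise. Put $\m:=i_\#\mu$ and disintegrate $\mu=\int\mu_i\,\m(di)$. For $\pi\in\Pi(\mu,\nu)$ write $\pi_i(dx,dy):=\mu_i(dx)\pi_x(dy)$. We can now state the main result.

\begin{theorem}\label{thm:main}
Let $\mu,\nu\in\sP$ and let $h$ be convex and satisfy \eqref{eq:growth}. Suppose that $d=1$ or $\nu\ll\Leb$. Then there is an $\m$-a.e.\ unique family $(\nu_i)$ in $\sP$, with $\nu=\int\nu_i\,\m(di)$, such that the following hold.
\begin{enumerate}
\item[(i)] $V_h(\mu,\nu)=\int h(\overline{\mu_i}-\overline{\nu_i})\,\m(di)$.
\item[(ii)] A coupling $\pi\in\Pi(\mu,\nu)$ is optimal if and only if, for $\m$-a.e.\ $i$,
\[
\pi_i\in\Pi(\mu_i,\nu_i)\quad\text{and}\quad x-\overline{\pi_x}\in\sF_h(\overline{\mu_i}-\overline{\nu_i})\ \text{ for $\mu_i$-a.e. }x.
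\]
\item[(iii)] The pairs are irreducible: $\csupp\hat\pi_x=\csupp\nu_{i(x)}$ for $\mu$-a.e.\ $x$.
\end{enumerate}
If $\nu\ll\Leb$, then in addition:
\begin{enumerate}
\item[(iv)] $\nu_{i(x)}\ll\sH^{\dim J(x)}|_{J(x)}$ for $\mu$-a.e.\ $x$;
\item[(v)] a Borel set $N$ is $\Pi^*$-polar if and only if $N\cap\gr J$ is $\Pi$-polar.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $(X,Y)\sim\pi\in\Pi^*(\mu,\nu)$. We first show that the law of $(i(X),Y)$ does not depend on $\pi$. On $\{\dim J(X)=0\}$ this is clear, since there $Y$ is the only point of $J(X)$.

If $\nu\ll\Leb$, then $J(X)=j(Y)$ a.s.\ by Theorem \ref{thm:nikodym}(i). So the law on $\{\dim J(X)\geq1\}$ is determined by $\nu$.

If $d=1$, the remaining cells are countably many open intervals. Let $(l,r)$ be one of them. Every other cell lies in $(-\infty,l]$ or in $[r,\infty)$, and so does its closure. Hence the measure $\pi(\{J=(l,r)\}\times\cdot)$ lives on $[l,r]$ and equals $\nu$ on $(l,r)$. If $l$ is finite, its mass at $l$ is $\nu((-\infty,l])-\mu(\{J\subseteq(-\infty,l]\})$, and symmetrically at $r$. None of this depends on $\pi$.

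Let $\nu_i$ be the conditional law of $Y$ given $i(X)=i$. Then $\pi_i\in\Pi(\mu_i,\nu_i)$ for every optimal $\pi$ and a.e.\ $i$. Taking $\pi=\hat\pi$ gives (iii) and the uniqueness of the family.

Next we show that, off a $\mu$-null set, the function $\ell_x$ of Lemma \ref{lem:Phi} depends only on $i(x)$. If $J(x)$ is a singleton, then $i(x)$ determines $x$. If $d=1$ and $J(x)$ is an interval, $\ell_x$ is determined by $\ell_x=\Phi$ on $J(x)$. If $\nu\ll\Leb$, the convex function $\Phi$ is finite $\nu$-a.e., hence differentiable $\nu$-a.e. By Theorem \ref{thm:nikodym}(i), for $\mu$-a.e.\ $x$ the cell $J(x)$ contains a point of differentiability, and $\ell_x$ is the tangent of $\Phi$ at every such point.

So for a.e.\ $i$ there is a vector $p_i$, the common slope, with $p_i\in\partial h(z_{\hat\pi}(x))$ for $\mu_i$-a.e.\ $x$. Since $h$ is affine on the convex set $\{z:p_i\in\partial h(z)\}$, we get $\int h(z_{\hat\pi})\,d\mu_i=h(\overline{\mu_i}-\overline{\nu_i})$. This proves (i).

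If $\pi_i\in\Pi(\mu_i,\nu_i)$, Jensen's inequality gives $\int h(z_\pi)\,d\mu_i\geq h(\overline{\mu_i}-\overline{\nu_i})$. By (i), $\pi$ is then optimal exactly when equality holds for a.e.\ $i$. So (ii) follows from \eqref{eq:jensen}.

Finally, (iv) is Theorem \ref{thm:nikodym}(ii) with $\rho=\nu$, and (v) follows from Theorems \ref{thm:nikodym}(i) and \ref{thm:cells}(iii).
\end{proof}

\begin{remark}
For the Euclidean norm the face condition in (ii) is \eqref{eq:euclid}. If moreover $d=1$, merge the pairs according to the sign of $\overline{\mu_i}-\overline{\nu_i}$. By (i) and (ii), the optimizers are the sums of a submartingale, a martingale and a supermartingale coupling of the three resulting pairs. This is the decomposition of \cite[Theorem 3.1]{BN}, where the three pairs are also located explicitly through potential functions. For strictly convex $h$, each piece is a translation followed by a martingale, as found on the line in \cite{BBP}.
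\end{remark}

\section{Constrained optimal transport}\label{sec:cot}
In \cite[Section 4]{BN} a second cost is optimized over $\Pi^*(\mu,\nu)$. We consider the Euclidean distance, in the case where $h$ is a norm and $\mu\leq_c\nu$, so that $\Pi^*(\mu,\nu)=\Pi_M(\mu,\nu)$. No assumption is made on the regularity of $\nu$.

\begin{theorem}\label{thm:GKL}
Let $\mu,\nu\in\sP$ with $\mu\leq_c\nu$ and $\mu\ll\Leb$. Suppose that $\pi$ maximizes $\int|x-y|\,d\pi$ over $\Pi_M(\mu,\nu)$, or that $\pi$ minimizes it and $\mu\wedge\nu=0$. Then, for $\mu$-a.e.\ $x$, $\supp\pi_x$ is the set of extreme points of its convex hull.
\end{theorem}

The plan of using a dual optimizer on each cell, and the first-order condition reached in Step 2, come from \cite{GKL} (see also \cite{DM2}). The missing ingredient was Theorem \ref{thm:nikodym}(ii). We give the whole argument.

\begin{proof}
Let $c(x,y):=\sigma|x-y|$, with $\sigma=\pm1$ chosen so that $\pi$ maximizes $\int c\,d\pi$. Since $\hat\pi$ is a martingale, $x\in J(x)$ for $\mu$-a.e.\ $x$. So Theorem \ref{thm:nikodym}(ii) applies to $\rho=\mu$. The set of $x$ at which the conclusion fails is analytic, hence measurable, so it suffices to prove the conclusion $\mu_J$-a.e.\ for a.e.\ cell $J$. Singleton cells are trivial.

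\textit{Step 1: a dual optimizer on each cell.} Lemma \ref{lem:dual} with $T(x)=x$ gives new functions $g_n$ and $\ell_{n,x}$ such that
\[
\tau_n(x,y):=g_n(y)-\ell_{n,x}(y)-c(x,y)\geq0,\qquad\int\tau_n\,d\pi\leq2^{-n},\qquad\sup_n\int\tau_n\,d\hat\pi<\infty.
\]
Thus $\tau_n\to0$ $\pi$-a.e., and $e_n(x):=\int\tau_n(x,\cdot)\,d\hat\pi_x$ is bounded in $L^1(\mu)$. By Koml\'os' theorem \cite{Ko}, an $L^1$-bounded sequence has a subsequence whose Ces\`aro means converge a.e.\ to a finite limit. Passing to such means, we keep $\tau_n\to0$ $\pi$-a.e.\ and gain $\sup_ne_n(x)<\infty$ $\mu$-a.e.

Discard the exceptional $x$, and let $x,x'$ lie in the same cell $J$. Since $\tau_n(x',\cdot)\geq0$,
\begin{equation}\label{eq:diff}
\ell_{n,x'}-\ell_{n,x}\leq\tau_n(x,\cdot)+c(x,\cdot)-c(x',\cdot).
\end{equation}
For $y\in J$, integrate this against a measure $\rho\leq L\hat\pi_x$ with mean $y$, as in \eqref{eq:core}. We obtain $(\ell_{n,x'}-\ell_{n,x})(y)\leq Le_n(x)+|x-x'|$. By symmetry, the affine functions $\ell_{n,x'}-\ell_{n,x}$ form a bounded sequence on $\aff J$.

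Fix a cell of dimension $k\geq1$ such that $\mu_J\ll\sH^k|_J$ and $\mu_J$ does not charge the discarded points. Identify $\aff J$ isometrically with $\R^k$ and fix a non-exceptional $x_0\in J$. Apply Koml\'os' theorem again, under a finite measure equivalent to $\mu_J$. Ces\`aro means of a subsequence of $\ell_{n,x}-\ell_{n,x_0}$ then converge on $\R^k$, for $\mu_J$-a.e.\ $x$, to affine functions $\ell_x$ that are Borel in $x$. By \eqref{eq:diff}, for all $x,x'$ in a set of full $\mu_J$-measure,
\begin{equation}\label{eq:contact}
\ell_{x'}-\ell_x\leq c(x,\cdot)-c(x',\cdot)\qquad\pi_x\text{-a.e.}
\end{equation}

\textit{Step 2: a first-order condition.} Let $\omega(x):=\pi_x(\{x\})$ and $\pi_x^\circ:=\pi_x-\omega(x)\delta_x$. If $\sigma=-1$, then $\omega=0$ a.e., because $\omega\mu\leq\mu\wedge\nu$. By Lusin's theorem and $\mu_J\ll\sH^k$, $\mu_J$-a.e.\ $x$ is a Lebesgue density point of a compact set $E\subseteq\R^k$ on which \eqref{eq:contact} holds and on which $\nabla\ell_x$, $\omega(x)$ and $\pi^\circ_x$ are continuous.

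Fix such an $x$ and a unit vector $e\in\R^k$. Let $x'\to x$ within $E$, with $(x'-x)/|x'-x|\to e$. Put
\[
q(y):=\frac{|x-y|-|x'-y|}{|x-x'|},\qquad B:=\frac{\ell_{x'}-\ell_x}{|x-x'|},\qquad u(y):=\frac{y-x}{|y-x|}.
\]
By \eqref{eq:contact}, $B\leq\sigma q$ holds $\pi_x$-a.e.\ and $B\geq\sigma q$ holds $\pi_{x'}$-a.e. Using the martingale property,
\begin{align*}
\int|\sigma q-B|\,d\pi_x&\leq\int(\sigma q-B)\,d\pi_x+\int(B-\sigma q)\,d\pi_{x'}\\
&=B(x')-B(x)+\sigma\int q\,d(\pi^\circ_x-\pi^\circ_{x'})-\sigma\big(\omega(x)+\omega(x')\big).
\end{align*}
Here $|B(x')-B(x)|\leq|\nabla\ell_{x'}-\nabla\ell_x|\to0$. Also $|q|\leq1$, $q\to e\cdot u$ locally uniformly off $x$, and $\pi^\circ_{x'}\to\pi^\circ_x$, a measure with no atom at $x$. So the right-hand side tends to $-2\sigma\omega(x)$. This forces $\omega(x)=0$ also when $\sigma=1$. Hence $B\to\sigma e\cdot u$ in $L^1(\pi_x)$.

The affine functions form a finite-dimensional, hence closed, subspace of $L^1(\pi_x)$, and $e$ was arbitrary. So there is an affine map $\Lambda:\R^k\to\R^k$ with $u=\Lambda$ $\pi_x$-a.e. By continuity, $u=\Lambda$ on $\supp\pi_x\setminus\{x\}$.

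\textit{Step 3: extreme points.} Since $\pi_x$ has mean $x$, the map $u$ is not $\pi_x$-a.e.\ constant. Therefore $|\Lambda(x)|=|\int u\,d\pi_x|<1$. As $x$ is not an atom of $\pi_x$, it follows that $x\notin\supp\pi_x$.

Suppose that $y\in\supp\pi_x$ is a convex combination, with positive weights, of other points $y_l\in\supp\pi_x$. Then the unit vector $u(y)$ is the same combination of the unit vectors $u(y_l)$, so all of them coincide. Thus $y$ and $y_1$ are distinct points of one ray from $x$, with $\Lambda(y)=\Lambda(y_1)$. Then $\Lambda$ is constant on the line through them, and $|\Lambda(x)|=1$, a contradiction.
\end{proof}

\section{Singular targets}\label{sec:singular}
In this section $h$ is a norm and $\mu\leq_c\nu$. In \cite[Example 2.2]{DT}, $\mu_0$ and $\nu_0$ are finitely supported in the plane, and the second marginal of $\pi_i$ depends on $\pi\in\Pi_M(\mu_0,\nu_0)$. So Theorem \ref{thm:main}(ii) fails for general $\nu$ whenever $d\geq2$.

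\begin{remark}
For $d\geq3$, no condition on Hausdorff dimension can replace $\nu\ll\Leb$. Let $t$ be uniform on $[0,1]^{d-2}$. Let the $l$-th binary digits of the two coordinates of $f(t)\in[0,1]^2$ be the digits of $t_1$ in positions $(2l)^2$ and $(2l+1)^2$. The law of $(f(t),t)$ gives mass at most $2^{-dn+\sqrt n}$ to each dyadic cube of side $2^{-n}$. Hence it vanishes on sets of dimension less than $d$.

Take $X_0\sim\mu_0$ and $Y_0\sim\nu_0$ independent of $t$, and let $\mu,\nu$ be the laws of $(X_0+f(t),t)$ and $(Y_0+f(t),t)$. Then $\nu$ also vanishes on such sets. Every martingale coupling preserves $t$, because $|t|^2$ has the same integral under both marginals. So the problem is a mixture of translates of the planar one, and the splitting of $\nu$ again depends on the coupling.
\end{remark}

One might still hope to keep Theorem \ref{thm:main}(v) by adding suitable boundary points to $\gr J$. This works on the line \cite{BNT}. In the description of polar sets in \cite[Theorem 2.5]{DT}, the added points may depend on the polar set. We show that this dependence cannot be avoided.

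\begin{proposition}\label{prop:nocarrier}
For $d\geq4$ there are compactly supported $\mu\leq_c\nu$ with the following property. Every Borel set $\Sigma$ that carries all martingale couplings contains a Borel set that is null for all martingale couplings but is not $\Pi$-polar.
\end{proposition}
\begin{proof}
It suffices to take $d=4$.

\textit{Step 1: the marginals.} Let $q_k:=2^{100^k}$ and $\varepsilon_k:=1/q_k$ for $k\geq0$, and $M_k:=2^{k+4}$. For integer sequences indexed by $k\geq1$ put
\[
[\alpha]:=\sum_k\alpha_k\varepsilon_k,\qquad\Theta(\alpha,\kappa,\beta):=\Big([\alpha],\ \sum_k(\kappa_k\varepsilon_{k-1}\varepsilon_k+\beta_k\varepsilon_k^2)\Big).
\]
If $|u_k|\leq M_k$ for all $k$, then
\begin{equation}\label{eq:square}
([u],[u]^2)=\Theta\big(u,r(u),(u_k^2)_k\big),\qquad r_k(u):=2u_kq_{k-1}\sum_{j<k}u_j\varepsilon_j,
\end{equation}
and $r_k(u)$ is an integer with $|r_k(u)|\leq2|u_k|q_{k-1}$.

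Take independent random variables: $\alpha_k$ and $\beta_k$ uniform on $\{1,\dots,M_k\}$, $\kappa_k$ uniform on $\{1,\dots,M_kq_{k-1}\}$, and $\xi_k\in\{0,1\}$ with mean $1/k$. Let $Q:=\Theta(\alpha,\kappa,\beta)$, and for $s\in\{0,1\}^{\mathbb N}$ let
\[
P_s:=Q+([s],[s]^2)=\Theta(\alpha+s,\kappa+r(s),\beta+s).
\]
Comparing digits, the laws of $P_s$ and $Q$ differ by at most $\sum_k4/M_k=1/4$ on any set. So the laws of $P_s$ and $P_\xi$ differ by at most $1/2$, and they are not mutually singular.

Embed the plane in $\R^4$ by $\iota(a,b):=(a,a^2,w,aw)$, where $w:=b-a^2$. Let $\nu$ and $\mu$ be the laws of $Y:=\iota(P_\xi)$ and $X:=\E[Y\mid Q]$. A point $(a,b)$ lies on the parabola $Q+\{(t,t^2):t\in\R\}$ if and only if
\[
w=\lambda_Q(a):=Q_2+Q_1^2-2Q_1a.
\]
Hence $X_1-Q_1$ is constant and $X_3=\lambda_Q(X_1)$. So $Q=Q(X)$ is a continuous function of $X$.

\textit{Step 2: all martingale couplings.} Realize any $\pi\in\Pi_M(\mu,\nu)$ as the law of $(X,\iota(P'))$. Here $P'=\Theta(\alpha',\kappa',\beta')$, and $(\alpha',\kappa',\beta')$ is distributed as $(\alpha+\xi,\kappa+r(\xi),\beta+\xi)$. The expression $(w-\lambda_Q(a))^2-w^2$ is affine in $\iota(a,b)$, with coefficients that are bounded functions of $X$. So $\E(w-\lambda_Q(a))^2$ is the same for all martingale couplings, and it vanishes for $(X,Y)$. Therefore $P'-Q=([u],[u]^2)$ a.s., where $u:=\alpha'-\alpha$. By \eqref{eq:square},
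\[
\sum_k(A_k\varepsilon_{k-1}\varepsilon_k+B_k\varepsilon_k^2)=0,\qquad A_k:=\kappa_k'-\kappa_k-r_k(u),\quad B_k:=\beta'_k-\beta_k-u_k^2.
\]
These coefficients are integers with $|A_k|\leq4M_kq_{k-1}$ and $|B_k|\leq2M_k^2<q_k/q_{k-1}-1$. Multiply the identity by $q_k^2$. The terms before $B_k$ become multiples of $q_k/q_{k-1}$, and those after it have total modulus less than $1$. Hence $B_k=0$, and
\begin{equation}\label{eq:rare}
\E u_k^2=\E\beta'_k-\E\beta_k=1/k.
\end{equation}

\textit{Step 3: the polar sets.} Let $N_s:=\{(x,y):y=\iota(Q(x)+([s],[s]^2))\}$. On the event $(X,\iota(P'))\in N_s$ we have $[u]=[s]$, and therefore $u=s$ by the growth of $q_k$. By \eqref{eq:rare}, $\pi(N_s)\leq1/k$ whenever $s_k=1$. So if $s$ has infinitely many ones, $N_s$ is null for all martingale couplings.

The law $\gamma_s$ of $(X,\iota(P_s))$ is concentrated on $N_s$. The law of $(X,Y)$ is a martingale coupling, and it is the mixture of the $\gamma_s$ under the law of $\xi$. By the Borel--Cantelli lemma, $\xi$ has infinitely many ones a.s. Hence $\gamma_s(\Sigma\cap N_s)=1$ for some $s$ with infinitely many ones.

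The first marginal of $\gamma_s$ is $\mu$, and its second marginal is not singular to $\nu$. So some non-zero measure below $\gamma_s$ has marginals below $\mu$ and $\nu$. It can be completed to a coupling, and this coupling charges $\Sigma\cap N_s$.
\end{proof}

\end{document}
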